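\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\vt}{\vartheta}
\newcommand{\vr}{\varrho}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}

\title[Sharp thresholds for the stability of vacuum]{Sharp regularity thresholds for the stability of vacuum in the one-dimensional screened Vlasov-Poisson equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

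\begin{document}
\begin{abstract}
We determine the Gevrey regularity needed for dispersive decay of small, localized solutions to the screened Vlasov-Poisson equation on $\R\times\R$. For repulsive interactions, Gevrey-$3$ data lead to sharp decay and modified scattering. In every larger Gevrey class, and hence in finite regularity, this is false: a two-stream instability prevents the force field from decaying faster than $t^{-3/2}$, up to logarithms. For attractive interactions we show that the Gevrey-$2$ class of Wei's stability theorem is optimal.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We consider the long-time behavior of small solutions $f(t,x,v)\geq0$ to the screened Vlasov-Poisson equation on the line,
\begin{equation}\label{eq:VP}
\p_tf+v\p_xf+E\p_vf=0,\qquad E=-\iota\,\p_x\phi,\qquad (1-\p_x^2)\phi=\rho=\int_\R f\,dv .
\end{equation}
Here $\iota=+1$ for repulsive and $\iota=-1$ for attractive interactions. To shorten the formulas, the data $f_0$ are prescribed at time $t=1$.

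In dimensions $d\geq2$ small solutions of finite regularity decay \cite{CHL,Duan} and scatter freely \cite{IRW}, whatever the sign of the interaction. For $d=1$ the linear decay rate $t^{-2}$ of the field is critical, and the estimates lose derivatives. Iacobelli, Rossi and Widmayer \cite{IRW} controlled analytic solutions on long time intervals, with the bound $t^{-3/2}$ for the field, and conjectured global stability in Gevrey-$2$. Wei \cite{Wei} proved this for both signs. These works leave open whether infinite regularity is really needed and, if so, how much of it. We answer both questions. The answer depends on the sign $\iota$.

Regularity is measured by
\[
\norm{f}_{G^\sigma_\lambda}:=\sum_{\alpha\in\mathbb{N}_0^2}\frac{\lambda^{|\alpha|}}{(|\alpha|!)^\sigma}\norm{\p^\alpha f}_{L^1(\R^2)},\qquad \sigma>1,\quad\lambda>0,
\]
and localization by support in a strip $\{|x-v|\leq R\}$, which includes all compactly supported data. Such data have unique global classical solutions. Indeed, $E$ is bounded by the mass, so that the support stays in a strip, and hence $\rho$ and $\p_xE$ are bounded on bounded time intervals.

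Our first result lowers the regularity required in the repulsive case.

\begin{theorem}[Modified scattering in Gevrey-$3$]\label{thm:stab}
Let $\iota=+1$ and $\lambda,R>0$. There exist $\eps_0,C>0$ such that if $f_0\geq0$ is supported in $\{|x-v|\leq R\}$ and $\norm{f_0}_{G^3_\lambda}\leq\eps\leq\eps_0$, then for all $t\geq1$ and $m\geq0$
\begin{equation}\label{eq:decay}
\norm{\p_x^m\rho(t)}_{L^\infty}\leq C^{m+1}(m!)^3\,\eps\, t^{-1-m},\qquad \norm{E(t)}_{L^\infty}\leq C\eps t^{-2}.
\end{equation}
Moreover, there exist a smooth function $E_\infty$ and $\gamma_\infty\in W^{1,\infty}(\R^2)$ such that
\begin{equation}\label{eq:scat}
\norm{t^2E(t,tv)-E_\infty(v)}_{L^\infty_v}+\norm{f(t,x+tv-\log (t) E_\infty(v),v)-\gamma_\infty(x,v)}_{L^\infty_{x,v}}\leq C\eps\frac{1+\log t}{t}.
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Wei \cite{Wei} assumes $f_0\in W^{4,1}$ and $\norm{(\p_x+\p_v)^{m+1}f_0}_{L^1}\leq 10^{-4}(m!)^2$ for all $m\geq0$. He needs no support condition, so his theorem is not contained in ours. Our proof of \eqref{eq:decay} also uses Gevrey regularity only along $\p_x+\p_v$.
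\item The asymptotics \eqref{eq:scat} have the same form as for the unscreened equation in $d=3$ \cite{IPWW,FOPW}.
\end{enumerate}
\end{remark}

Our second result shows that neither Theorem \ref{thm:stab} nor, in the attractive case, Wei's theorem extends to a larger Gevrey class. Let $\mathcal D^\sigma_\lambda$ be the closure in $G^\sigma_\lambda$ of its nonnegative elements with compact support in $\{|x-v|\leq3\}$.

\begin{theorem}[Instability beyond the threshold]\label{thm:instab}
Let $\sigma>3$ if $\iota=+1$, and $\sigma>2$ if $\iota=-1$.
\begin{enumerate}
\item[(i)] There exist $c>0$, times $t_j\to\infty$ and real functions $\mu_j$, supported in a fixed compact subset of $\{|x-v|\leq3\}$, such that $\mu_j\to0$ and $\mu_j^2\to0$ in $G^\sigma_\lambda$ for every $\lambda>0$, while the solutions with data $\mu_j^2$ satisfy
\[
\norm{E_j(t_j)}_{L^\infty}\geq c\,t_j^{-3/2}(\log t_j)^{-5}.
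\]
\item[(ii)] For every $\lambda>0$, the data whose solution satisfies
\[
\limsup_{t\to\infty}\ t^{3/2}(\log t)^{6}\norm{E(t)}_{L^\infty}=\infty
\]
form a residual subset of $\mathcal D^\sigma_\lambda$. In particular, there are such data of arbitrarily small norm.
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The data in (i) tend to zero in every weighted Sobolev space, also in the variable $\mu=\sqrt f$ of \cite{IRW} (up to sign). Thus the finite regularity theory for $d\geq2$ has no analogue for $d=1$. We make no claim about the dynamics after the instability has developed.
\item Gevrey-$3$ is also the critical class for Landau damping on the torus, because of plasma echoes \cite{BMM,IPWW2,Bed,Luo}. The mechanism here is different: the expansion of the gas brings it into a regime where it is spectrally unstable.
\item The two-stream instability is known to cause nonlinear instability of homogeneous equilibria \cite{GS}, failure of the quasineutral limit \cite{HKH}, and ill-posedness of singular Vlasov equations \cite{HKN,Bar}. In Theorem \ref{thm:instab} it arises from arbitrarily small data near vacuum.
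\end{enumerate}
\end{remark}

\subsection{Discussion of proofs}
The following heuristic explains the exponents. At time $t$ a small, localized solution has density $\eps/t$, and its velocities at a given point fill an interval of length $O(1/t)$. For $t\gg1/\eps$ the interaction energy per particle $\eps/t$ dominates the thermal energy $t^{-2}$, so smallness no longer implies spectral stability. A perturbation of frequency $k$ in the variable $x/t$ grows at most at the rate $\sqrt{\eps/t}\,\min\{1,k/t\}$, and for $\iota=-1$ the Jeans instability attains this rate. For $\iota=+1$ growth can only come from the relative streaming of the particles, whose rate is $k/t^2$. The total growth exponents are therefore
\[
\int_0^\infty\sqrt{\eps/t}\,\min\{1,k/t\}\,dt\simeq(\eps k)^{1/2}\qquad\text{and}\qquad\int_0^\infty\min\{\sqrt{\eps/t},k/t^2\}\,dt\simeq(\eps k)^{1/3}.
\]

\subsubsection{Stability}
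We use pseudo-conformal variables as in \cite{FOPW}, and write the gas as a superposition of pressureless fluids as in \cite{Gre,Bar,BEH}. The key estimate is Proposition \ref{prop:lin} for the linearized equations. At early times it loses no derivatives and allows growth at the plasma frequency. At late times it uses an energy in which the leading interaction terms cancel, so that analyticity is lost essentially at the streaming rate. This energy degenerates at vacuum, and we regularize it in the spirit of weakly hyperbolic equations \cite{CJS}. A Newton iteration with analytic smoothing \cite{Mos,Zeh} then solves the nonlinear problem.

\subsubsection{Instability}
The function $\eps F(tv-x)$ solves \eqref{eq:VP} exactly. We take for $F$ two narrow beams and construct a periodic perturbation that is exponentially small at a large time $t_0$ and grows to relative size one. As in \cite{Met,HKN}, the nonlinear terms are controlled by analyticity in the fast variable. We cut off this solution at time $t_0$ and solve backward to obtain the initial data. After time $t_0$, screening prevents the cutoff from affecting the instability.

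\section{Modified scattering in Gevrey-$3$}\label{sec:stab}

\subsection{Setting}
Let
\[
\tau=1-1/t,\qquad y=x/t,\qquad w=tv-x,\qquad g(\tau,y,w)=f(t,x,v).
\]
We use $t$ and $\tau$ interchangeably, with $d\tau=t^{-2}dt$, and write $\p=\p_y$. Then \eqref{eq:VP} becomes
\begin{equation}\label{eq:g}
\p_\tau g+w\p g+\cE\p_wg=0,\qquad \cE=-\iota t\p KN,\qquad N=\int g\,dw,\qquad K=(1-t^{-2}\p^2)^{-1},
\end{equation}
and $\rho(t,ty)=t^{-1}N(\tau,y)$, $E(t,ty)=t^{-3}\cE(\tau,y)$. The operator $K$ is the convolution with $\frac t2e^{-t|y|}$, a contraction on every $L^p$, and $\p^2K=t^2(K-1)$.

Suppose that $g(\tau_0)=g^{\rm in}\geq 0$ is supported in $\{|w|\leq R\}$. We label particles by their velocity $b\in[-R,R]$ at time $\tau_0$, write $\ip{\cdot}=\int_{-R}^R\cdot\,db$, and look for $n(\tau,y,b)$, $u(\tau,y,b)$ with
\begin{equation}\label{eq:fluid}
\p_\tau n+\p(un)=0,\qquad \p_\tau u+u\p u=-\iota t\p K\ip{n},\qquad (n,u)(\tau_0)=(g^{\rm in}(y,b),b).
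\end{equation}
For a classical solution the integral curves of $u$ are characteristics of \eqref{eq:g}. Hence transporting $g^{\rm in}$ by the field $-\iota t\p K\ip n$ gives the solution of \eqref{eq:g}, and $N=\ip n$.

Section \ref{sec:instab} requires a backward problem, so we treat two cases at once:
\begin{itemize}
\item[(F)] $\iota=+1$, $\tau_0=0$, $I=[0,1)$, $\Lambda=1$, $L=1+\log t$, $\Theta(h)=h^{-1/2}$;
\item[(B)] $\iota=\pm1$, $\tau_0\in(0,1)$, $I=[0,\tau_0]$, $\Lambda=L=1+\log t_0$, $\Theta(h)=\min\{h^{-1},\sqrt{t_0}\}$.
\end{itemize}
We split off the velocity common to all the fluids:
\[
u=p+W[n],\qquad W[n](\tau):=-\iota\int_{\tau_0}^\tau t\p K\ip{n}\,d\tau' .
\]
Note that $|\int_{\tau_0}^\tau t\,d\tau'|\leq L$. The second equation in \eqref{eq:fluid} now reads $\p_\tau p+\p(u^2/2)=0$.

For $0<h\leq1$ let
\[
\norm{z}_h=\sum_{j\geq0}\frac{h^j}{j!}\sup_b\norm{\p^jz}_{L^2_y},\qquad [z]_h=\sum_{j\geq0}\frac{h^j}{j!}\norm{\p^jz}_{L^\infty_{y,b}} .
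\]
Then $\frac{d}{dh}\norm z_h=\norm{\p z}_h$, and for $h'<h$
\begin{equation}\label{eq:rules}
\begin{gathered}
\norm{az}_h\leq[a]_h\norm z_h,\qquad [z]_h\leq\norm z_h+\norm{\p z}_h,\qquad \norm{\p z}_{h'}\leq\frac{\norm z_h}{h-h'},\\
\sum_{j}\frac{h^j}{j!}\sup_b\norm{[\p^j,a]z}_{L^2_y}\leq h[\p a]_h\norm z_h .
\end{gathered}
\end{equation}
The product and commutator bounds also hold with $L^2_b$ in place of $\sup_b$.

\subsection{Linear analysis: energy estimates}
In this subsection constants depend only on $R$. We call $(n,p)$ \emph{$(h,\eta)$-admissible} if on $I$
\begin{equation}\label{eq:adm}
\sum_{i\leq3}\big([\p^in]_h+[\p^i(p-b)]_h\big)+t^{-1/2}\big(\norm{\p_\tau n}_{L^\infty}+\norm{\p_\tau p}_{L^\infty}\big)\leq\eta^2,\qquad n\geq-\frac h2 .
\end{equation}
The pair need not solve \eqref{eq:fluid}. For $u=p+W[n]$ we have $[u-b]_h+[\p u]_h+[\p^2u]_h\leq C\eta^2L$. The linearized system is
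\begin{equation}\label{eq:lin}
\p_\tau\nu+\p(u\nu+nq)=S_1,\qquad \p_\tau q+\p(uq)+\iota t\p K\psi=S_2,\qquad\psi=\ip\nu,
\end{equation}
with $(\nu,q)(\tau_0)=(\nu_0,0)$. We set $Z=(\nu,q-W[\nu])$ and
\[
|Z|_h=\sup_I\big(\norm Z_h+t^{-1/2}\norm{\p_\tau Z}_h\big),\qquad \cS=\norm{\nu_0}_h+\sup_It^{-1/2}\big(\norm{S_1}_h+\norm{S_2}_h\big).
\]

\begin{proposition}[Linear estimate]\label{prop:lin}
There exist $\eta_0,C_0>0$ such that the following holds in cases (F) and (B). If $\eta^2\Lambda\leq\eta_0^2$ and $(n,p)$ is $(h,\eta)$-admissible, then \eqref{eq:lin} has a unique solution, and
\[
|Z|_{9h/10}\leq C_0\Lambda h^{-C_0}e^{C_0\eta\Theta(h)}\,\cS .
\]
\end{proposition}

\begin{proof}
The triple $(\nu,q,\p q)$ solves transport equations coupled by operators that are bounded on each $H^j$, locally in time. This gives existence and uniqueness.

Primes denote derivatives in $\tau$ in case (F) and in $-\tau$ in case (B). We will decrease the radius of analyticity fewer than twenty times, each time by at most $h/200$, and we write $\vr$ for its current value. The letter $M$ stands for any quantity bounded by $C\Lambda h^{-C}e^{C\eta\Theta(h)}$.

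\medskip\noindent\textbf{Step 1: transport and early times.}
If $\p_\tau z+\p(uz)=S$, the $L^2$ estimates for $\p^jz$ and \eqref{eq:rules} give, for a variable radius $\vr(\tau)\leq h$,
\begin{equation}\label{eq:transport}
\norm z_\vr'\leq(\vr'+\vr[\p u]_h)\norm{\p z}_\vr+2[\p u]_h\norm z_\vr+\norm S_\vr .
\end{equation}
We choose $\vr'=-\vr[\p u]_h$. Since $\int_I[\p u]_h\,d\tau\leq C\eta_0^2$, this costs at most $h/200$ if $\eta_0$ is small.

Apply \eqref{eq:transport} to $\nu$, $q$ and $\p q$, and let
\[
Q=\norm q_\vr+\norm{\p q}_\vr+c\norm\nu_\vr,\qquad c=\frac{t^2}{1+\eta\sqrt t}\in[\tfrac12,t^2].
\]
The coupling terms satisfy
\[
\norm{t\p K\psi}_\vr+\norm{t\p^2K\psi}_\vr\leq Ct^3\norm\nu_\vr,\qquad \norm{\p(nq)}_\vr\leq\eta^2(\norm q_\vr+\norm{\p q}_\vr).
\]
Since $t^3/c=t+\eta t^{3/2}$, $\eta^2c\leq\eta t^{3/2}$ and $|c'|\leq2tc$, we obtain
\[
Q'\leq C(t+\eta t^{3/2}+\eta^2L)Q+\norm{S_2}_\vr+\norm{\p S_2}_\vr+t^2\norm{S_1}_\vr .
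\]
On any time interval on which $t\leq T_*$, it follows that
\begin{equation}\label{eq:early}
Q\leq CT_*^Ce^{C\eta\sqrt{T_*}}\big(Q_{\rm initial}+h^{-1}\cS\big).
\end{equation}
This computation also closes for the partial sums defining the norms. It therefore shows that the solution is analytic with radius $99h/100$ on every compact subinterval of $I$. In particular the series used below converge.

\medskip\noindent\textbf{Step 2: late times in case (F).}
Let $T_h=A/h$, with $A\geq1$ a constant to be chosen. By \eqref{eq:early}, $\norm\nu_\vr+\norm q_\vr\leq M\cS$ for $t\leq T_h$. From now on $t\geq T_h$.

Put $\omega=n+h$, so that $h/2\leq\omega\leq2$ and $|n|\leq\omega$. Let $(\cdot,\cdot)_\omega$ and $\norm\cdot_\omega$ be the inner product and the norm of $L^2(\omega^{-1}dy\,db)$. The energy is
\[
\cH(\nu,q)^2=\norm\nu_\omega^2+\norm J_\omega^2+t\int\psi K\psi\,dy,\qquad J=\omega q+p\nu .
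\]
As $|p|\leq R+1$, we have $\norm{\omega q}_\omega\leq C\cH$. In terms of $L^2_{y,b}$ norms, using $th\geq1$,
\begin{equation}\label{eq:equiv}
C^{-1}(\norm\nu+\sqrt h\norm q)\leq\cH(\nu,q)\leq C(\sqrt t\norm\nu+\norm q).
\end{equation}
Write $W=W[n]$, $Dz=\p_\tau z+\p(Wz)$ and $\dot z=\p_\tau z+W\p z$. From \eqref{eq:lin},
\begin{align*}
D\nu&=-\p(p\nu+nq)+S_1,\\
DJ&=-\omega t\p K\psi-\omega\p(pq)-p\p(p\nu+nq)+\dot\omega q+\dot p\nu+\omega S_2+pS_1,\\
D\psi&=-\p\ip J+h\p\ip q+\ip{S_1}.
\end{align*}
With $\Phi=K\psi$, integration by parts gives
\begin{align*}
(\norm z_\omega^2)'&=2(z,Dz)_\omega-\iint\Big(\frac{\dot\omega}\omega+\p W\Big)\frac{z^2}\omega\,dy\,db,\\
\Big(t\int\psi K\psi\Big)'&=2t\int\Phi\,D\psi-t\int\p W\big(\Phi^2-t^{-2}(\p\Phi)^2\big)+\int\psi\,(tK)'\psi ,
\end{align*}
and $\int\psi K\psi=\int\Phi^2+t^{-2}(\p\Phi)^2$. The first terms of $DJ$ and $D\psi$ contribute
\[
-2t\int\ip J\p\Phi-2t\int\Phi\,\p\ip J=0 .
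\]
This cancellation is where $\iota=+1$ is used. With $\cH_1=\cH(\p\nu,\p q)$ and $a=\eta^2t^{1/2}/h$, the other terms are bounded as follows.
\begin{itemize}
\item By \eqref{eq:adm}, $|\dot\omega|+|\dot p|+|\p n|+|\p p|+|\p W|\leq C\eta^2t^{1/2}\leq Ca\omega$. So the terms with a derivative on a coefficient contribute at most $Ca\cH^2$.
\item The terms of $D\nu$ and $DJ$ containing $\p\nu$ or $\p q$ contribute at most $C\cH\cH_1$, since $|n|\leq\omega$.
\item By \eqref{eq:equiv}, the term $h\p\ip q$ contributes at most $C\sqrt t\,h\norm{\p q}\cH\leq C\sqrt{th}\,\cH\cH_1$.
\item At frequency $\zeta$, the symbol of $(tK)'$ is $tK(t+2\zeta^2K/t)\leq tK(t+|\zeta|)$. This contributes at most $t\cH^2+\cH\cH_1$.
\end{itemize}
Hence
\begin{equation}\label{eq:energy}
\cH'\leq(t/2+Ca)\cH+C\sqrt{th}\,\cH_1+\cH(S_1,S_2).
\end{equation}

The pair $(\p^j\nu,\p^jq)$ solves \eqref{eq:lin} with the sources
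\[
\p^jS_1-\p\big([\p^j,u]\nu+[\p^j,n]q\big),\qquad \p^jS_2-\p\big([\p^j,u]q\big).
\]
Let $\fE=\sum_j\frac{\vr^j}{j!}\cH(\p^j\nu,\p^jq)$, and let $\fE_1$ be the same sum for $(\p\nu,\p q)$. By \eqref{eq:rules} and \eqref{eq:equiv}, the commutators contribute to $\fE'$ at most
\[
Ch\big(\sqrt t\,(L+h^{-1/2})+Lh^{-1/2}\big)(\fE+\fE_1).
\]
Summing \eqref{eq:energy} thus yields
\[
\fE'\leq(\vr'+\beta)\fE_1+(t/2+Ca+\beta)\fE+Ct\cS,\qquad\beta=C\sqrt{th}\,(1+\sqrt hL).
\]
We have
\[
\int_{t\geq T_h}\beta\,d\tau\leq ChA^{-1/2}(1+\log A),\qquad\int_{t\geq T_h}a\,d\tau\leq2\eta^2h^{-1/2}.
\]
Fix $A$ so that the first integral is at most $h/200$, and take $\vr'=-\beta$. Since $(\sqrt t)'=\frac t2\sqrt t$ and $\int\sqrt t\,d\tau<\infty$, Gr\"onwall's inequality gives $\fE\leq M\cS\sqrt t$. As $\norm\psi_{L^2}\leq\norm{K^{1/2}\psi}_{L^2}+\norm{K^{1/2}\p\psi}_{L^2}$, we get $\norm\psi_\vr\leq M\cS$ on all of $I$.

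Finally, apply \eqref{eq:transport} on $I$, first to $q$ with the source $S_2-t\p K\psi$, and then to $\nu$ with the source $S_1-\p(nq)$. This gives
\begin{equation}\label{eq:nuq}
\norm q_\vr\leq M\cS(1+\log t),\qquad\norm\nu_\vr\leq M\cS .
\end{equation}

\medskip\noindent\textbf{Step 3: late times in case (B).}
Now let $T_h=(A/h)^2$. If $t_0\leq T_h$, then \eqref{eq:early} already gives \eqref{eq:nuq}. Otherwise consider, for $T_h\leq t\leq t_0$,
\[
Q=\norm\nu_\vr+\gamma\norm q_\vr,\qquad\gamma=\frac h{A\Lambda},
\]
and let $Q_1$ be the same quantity for $(\p\nu,\p q)$. Since $[u]_h+[\p u]_h\leq C$ in case (B), the equations directly give
\[
Q'\leq(\vr'+\beta)Q_1+\beta Q+t^{1/2}\cS,\qquad\beta=C(1+\eta^2/\gamma+\gamma t).
\]
Here $\int_{T_h\leq t\leq t_0}\beta\,d\tau\leq Ch/A$, which is at most $h/200$ for large $A$. With $\vr'=-\beta$ we get $Q\leq C\cS$. Continuing backward with \eqref{eq:early} and $T_*=T_h$, we obtain \eqref{eq:nuq} on $I$.

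\medskip\noindent\textbf{Step 4: conclusion.}
We have $\p_\tau Z=(S_1-\p(u\nu+nq),\,S_2-\p(uq))$ and $Z(\tau_0)=(\nu_0,0)$. In both cases $[u]_h+[\p u]_h\leq C(1+\log t)$. So \eqref{eq:nuq} and $(1+\log t)^2\leq Ct^{1/2}$ give $\norm{\p_\tau Z}_\vr\leq M\cS t^{1/2}$, which is integrable in $\tau$.
\end{proof}

\subsection{Nonlinear analysis: iteration scheme}
Let $h_j=(4/5)^j$ for $j\geq0$.

\begin{proposition}[Gevrey solutions]\label{prop:newton}
Let $\sigma\geq2$ and $\lambda_0>0$. There exist $c,C>0$, depending only on $R,\sigma,\lambda_0$, such that the following holds in cases (F) and (B). Suppose that $\eta^2\Lambda\leq\eta_0^2$, that $\eps\leq c\min\{\Lambda^{-4},\eta^2\Lambda^{-1}\}$, and that
\[
P_j\geq\max\big\{\lambda_0h_j^{-1/(\sigma-1)},\,8C_0\eta\Theta(h_j)\big\},\qquad P_{j+1}\leq\tfrac54P_j .
\]
If $g^{\rm in}=\sum_jg_j\geq0$ with $\norm{g_j}_{h_j}\leq e_j:=\eps e^{-P_j}$, then \eqref{eq:fluid} has a classical solution on $I$, and
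\begin{equation}\label{eq:gevrey}
\norm{\p^mn}_{L^\infty}+\norm{\p^m(p-b)}_{L^\infty}\leq\Lambda\eps\,C^{m+1}(m!)^\sigma,\qquad m\geq0 .
\end{equation}
\end{proposition}

\begin{proof}
For $U=(n,p-b)$ let $\mathcal N(U)=\p_\tau U+\p(un,u^2/2)$, where $u=p+W[n]$. Set $U_0=0$, $\mathcal R_j=\mathcal N(U_j)$ and $U_{j+1}=U_j+Z_j$. Here $Z_j$ comes from the solution $(\nu_j,q_j)$ of \eqref{eq:lin} with background $U_j$, sources $-\mathcal R_j$ and datum $g_j$. Since $\mathcal N$ is quadratic,
\[
\mathcal R_{j+1}=\p(\nu_jq_j,\,q_j^2/2).
\]
We show by induction that $U_j$ is $(h_j,\eta)$-admissible and that $\norm{\mathcal R_j}_{h_j}\leq e_jt^{1/2}$. This is clear for $j=0$. Assuming it up to $j$, Proposition \ref{prop:lin} gives
\begin{equation}\label{eq:Zj}
|Z_i|_{9h_i/10}\leq C\Lambda h_i^{-C}\eps e^{-7P_i/8},\qquad i\leq j .
\end{equation}
Any power of $h_i^{-1}$ is bounded by a constant times $e^{P_i/8}$. Using \eqref{eq:rules} and $L^2\leq C\Lambda^2t^{1/2}$, we find
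\[
t^{-1/2}\norm{\mathcal R_{j+1}}_{h_{j+1}}\leq C\Lambda^4h_j^{-C}\eps^2e^{-7P_j/4}\leq C\Lambda^4\eps\,e_{j+1}\leq e_{j+1}.
\]
Summing \eqref{eq:Zj} bounds the left side of the first inequality in \eqref{eq:adm}, for $U_{j+1}$ at radius $h_{j+1}$, by $C\Lambda\eps\leq\eta^2$.

It remains to check the lower bound. The density $n_{j+1}$ solves the continuity equation with a velocity satisfying $\int_I\norm{\p u}_{L^\infty}d\tau\leq1$. The source is the first component of $\mathcal R_{j+1}$, which is pointwise at most $C\eps h_{j+1}t^{1/2}$ in modulus. The datum is $g^{\rm in}-\sum_{i>j}g_i\geq-C\eps h_{j+1}$. Integration along characteristics gives $n_{j+1}\geq-C\eps h_{j+1}\geq-h_{j+1}/2$, which closes the induction.

By \eqref{eq:Zj}, $U=\sum_jZ_j$ converges together with $\p_\tau U$ and all their $y$-derivatives, and solves $\mathcal N(U)=0$. Moreover
\[
\norm{\p^mU}_{L^\infty}\leq C\Lambda\eps\,m!\sum_jh_{j+1}^{-m}\exp\big(-\tfrac12\lambda_0h_j^{-1/(\sigma-1)}\big)\leq\Lambda\eps\,C^{m+1}(m!)^\sigma .\qedhere
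\]
\end{proof}

\subsection{Modified scattering}
\begin{proof}[Proof of Theorem \ref{thm:stab}]
We are in case (F), with $g^{\rm in}(y,b)=f_0(y,y+b)$. By Sobolev embedding, $\sup_b\norm{\p^mg^{\rm in}}_{L^2_y}\leq C^{m+1}(m!)^3\eps$. Hence for some $\lambda'>0$ depending on $\lambda$,
\[
\sup_b\norm{e^{\lambda'|D_y|^{1/3}}g^{\rm in}}_{L^2_y}\leq C\eps .
\]
Let $k_j=(\lambda'/4h_j)^{3/2}$ and $k_{-1}=0$, and let $g_j$ be the part of $g^{\rm in}$ with frequencies $k_{j-1}\leq|\zeta|<k_j$. We have $h_jk_j=\frac{\lambda'}4k_j^{1/3}$, and $k_{j-1}^{1/3}\geq\frac34k_j^{1/3}$ for $j\geq1$. Therefore
\[
\norm{g_j}_{h_j}\leq C\eps e^{-P_j},\qquad P_j=\tfrac{\lambda'}2k_j^{1/3}=:\lambda_0h_j^{-1/2}.
\]
Proposition \ref{prop:newton} applies with $\sigma=3$ and $\eta=\min\{\eta_0,\lambda_0/8C_0\}$ once $\eps_0$ is small, and \eqref{eq:gevrey} gives \eqref{eq:decay}.

By \eqref{eq:fluid} and \eqref{eq:gevrey}, $\norm{\p_\tau N}_{C^3}\leq C\eps L$. So $N$ has a limit $N_\infty$ as $\tau\to1$. With $E_\infty=-\p N_\infty$ and $e(t,y)=t^2E(t,ty)=-\p KN$, we get
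\[
\norm{e(t)-E_\infty}_{C^2}\leq C\eps L/t .
\]
The function $\gamma(t,x,v)=f(t,x+tv-\log(t)E_\infty(v),v)$ is constant along the flow of
\[
\frac{dx}{dt}=\frac{E_\infty(v)-e(t,y)}t+\frac{\log t}{t^2}E_\infty'(v)e(t,y),\qquad\frac{dv}{dt}=\frac{e(t,y)}{t^2},\qquad y=v+\frac{x-\log(t)E_\infty(v)}t .
\]
On $\{|x|\leq R+1\}$ this vector field has $C^1$ norm at most $C\eps Lt^{-2}$. Since $\gamma(1)$ is supported in $\{|x|\leq R\}$, the support of $\gamma$ stays in $\{|x|\leq R+1\}$, and $\norm{\nabla\gamma}_{L^\infty}\leq C\eps$. Thus $\norm{\p_t\gamma}_{L^\infty}\leq C\eps^2Lt^{-2}$, and \eqref{eq:scat} follows.
\end{proof}

\section{Instability beyond the threshold}\label{sec:instab}

Fix $\sigma'<\sigma$ with $\sigma'>3$ if $\iota=+1$ and $\sigma'>2$ if $\iota=-1$. For a large parameter $T$ let
\[
\eps=(\log T)^{-10},\qquad\Gamma=2\sqrt{\eps T},\qquad t_0=\eps^{1/2}T,\qquad k=\begin{cases}\sqrt\eps\,T^{3/2},&\iota=+1,\\ T\log T,&\iota=-1.\end{cases}
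\]
The symbol $o(\cdot)$ refers to $T\to\infty$. The restriction on $\sigma'$ ensures that
\begin{equation}\label{eq:room}
k^{1/\sigma'}+\log T=o(\Gamma).
\end{equation}
Let $F=F_0^2$, where $F_0$ is a real Gevrey-$2$ function supported in the two \emph{beams} $[\pm1-\ell,\pm1+\ell]$, and $F$ has mass $\frac12$ on each of them. The small width $\ell$ will not depend on $T$. We take $R=2$.

Consider solutions of \eqref{eq:fluid} of the form $n=\eps(F+\nu)$, $u=b+q$, which are $2\pi$-periodic in $\theta=ky$ and such that $q$ has mean zero in $\theta$. We use the time variable $\vt=2\sqrt{\eps t}$, with
\[
\vt_0:=\eps^{1/4}\Gamma\leq\vt\leq\vt_2:=\tfrac54\Gamma ,
\]
so that $\vt_0$ corresponds to $t_0$. Primes now denote $\p_\vt$. Set
\[
\xi=\frac k{\sqrt\eps\,t^{3/2}},\qquad\varpi=-\xi\p_\theta q .
\]
If $\iota=+1$ then $\xi=(\Gamma/\vt)^3>\frac12$, and if $\iota=-1$ then $\xi=o(1)$ uniformly. The Fourier coefficients in $\theta$ satisfy $\nu_0'=0$, $\varpi_0=0$ and, for $m\neq0$,
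\begin{equation}\label{eq:per}
\begin{aligned}
\nu_m'+im\xi b\,\nu_m-F\varpi_m&=-im\xi\,(\nu q)_m,\\
\varpi_m'+im\xi b\,\varpi_m+\tfrac3\vt\varpi_m+\iota\varkappa_m\ip{\nu_m}&=-\tfrac12m^2\xi^2(q^2)_m .
\end{aligned}
\end{equation}
Here $q_m=i\varpi_m/(m\xi)$, and $\varkappa_m=(1+t^2/(mk)^2)^{-1}=1+o(1)$ uniformly in $m$.

\subsection{Linear analysis: growth of a single mode}
Define the growth rate
\[
\fg=\Big(\sqrt{2\xi^2+\tfrac14}-\xi^2-\tfrac12\Big)_+^{1/2}\quad\text{if }\iota=+1,\qquad\fg=1\quad\text{if }\iota=-1 .
\]
It is a continuous function of $\vt/\Gamma$ with values in $[0,1]$. For $\iota=+1$ it is positive exactly when $\vt>\Gamma$. Thus $\fg_*=\Gamma^{-1}\int_0^{\vt_2}\fg\,d\vt$ is a positive constant independent of $T$. We set
\[
\kappa=\frac{\fg_*}{100},\qquad r(\vt)=\begin{cases}2,&\vt<\kappa\Gamma,\\ \fg+\kappa,&\vt\geq\kappa\Gamma,\end{cases}\qquad\text{so that}\quad r\geq\kappa,\quad\int_{\vt_0}^{\vt_2}r\leq(\fg_*+4\kappa)\Gamma .
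\]

\begin{lemma}[Linear growth]\label{lem:growth}
If $\ell$ is small enough, the following holds for all large $T$, with constants independent of $T$.
\begin{enumerate}
\item[(a)] For $m\neq0$ and $\vt'\leq\vt$, the propagator of the linear part of \eqref{eq:per} has norm at most $C\exp\int_{\vt'}^\vt(r+\kappa|m|)$ on $L^\infty_b\times L^\infty_b$.
\item[(b)] There is a function $H_0$, supported in the beams, with $\norm{\p_b^jH_0}_{L^\infty}\leq C^{j+1}(j!)^{\sigma'}$, such that the linear solution $Z^{\rm lin}=(\nu^{\rm lin},\varpi^{\rm lin})$ with $m=1$ and $Z^{\rm lin}(\vt_0)=(F_0H_0,0)$ satisfies
\[
\max_{[\vt_0,\vt_2]}|\ip{\nu^{\rm lin}}|\geq e^{(\fg_*-10\kappa)\Gamma}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first study linear solutions with $\nu_m=F\alpha$, in terms of $z=(\alpha,\varpi)\in L^2(F\,db;\mathbb C^2)$.

\medskip\noindent\textbf{Upper bounds.}
The transport terms are skew-adjoint, so $\norm z$ grows at rate at most $2$ in either direction of time. This suffices when $\vt\leq\kappa\Gamma$ or $|m|\geq2/\kappa$. In the remaining range put $\zeta=m\xi$ if $\iota=+1$, and $\zeta=0$ if $\iota=-1$. Then $\zeta$ stays in a fixed compact set, $\zeta'=o(1)$, and
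\[
z'=\mathcal A(\zeta)z+O(\ell+o(1))z,\qquad\mathcal A(\zeta)z=-i\zeta\operatorname{sgn}(b)z+(\varpi,-\iota\ip{F\alpha}).
\]
The operator $\mathcal A(\zeta)$ preserves the four-dimensional space of functions that are constant on each beam, as well as its orthogonal complement. On the complement it is a direct sum of $2\times2$ Jordan blocks with eigenvalues $\pm i\zeta$. On the four-dimensional space its eigenvalues $s$ solve
\[
(s^2+\zeta^2)^2+\iota(s^2-\zeta^2)=0 .
\]
These matrices do not depend on $F$ or $\ell$. The spectrum is imaginary, except for a pair of simple eigenvalues $\pm\fg$. This pair is present when $\iota=-1$, and when $\iota=+1$, $|m|=1$ and $\vt>\Gamma$. By compactness, $\norm{e^{s\mathcal A(\zeta)}}\leq Ce^{(\fg+\kappa/4)|s|}$ for $s\in\R$.

Divide time into steps of length $S$. On each step the propagator differs from $e^{\pm S\mathcal A(\zeta)}$, with $\zeta$ frozen, by $O(e^{CS}(\ell+o(1)))$, and $\fg$ varies by $o(1)$. Choose $S$ large, then $\ell$ small, then $T$ large. The norm of each step is then at most $\exp\int(\fg+\kappa)$. Hence, in both directions of time,
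\begin{equation}\label{eq:zbound}
\norm{z(\vt)}\leq C\exp\Big|\int_{\vt'}^\vt r\Big|\,\norm{z(\vt')},\qquad |m|<2/\kappa ,
\end{equation}
and the same holds for all $m\neq0$ with $r+\kappa|m|$ in place of $r$.

For general bounded data write $\nu_m=\nu^{\rm free}+F\alpha$, where $\nu^{\rm free}$ is the freely transported datum. Then $z$ solves the system above with the bounded source $(0,-\iota\varkappa_m\ip{\nu^{\rm free}})$. As $r\geq\kappa$, Duhamel's formula gives the bound of (a) for $\ip{\nu_m}$. Integrating the equations for $\varpi_m$ and then for $\nu_m$ at fixed $b$ gives (a).

\medskip\noindent\textbf{Lower bound.}
Let $m=1$. Let $\vt_a=(1+\kappa)\Gamma$ if $\iota=+1$, and $\vt_a=\kappa\Gamma$ if $\iota=-1$. On $[\vt_a,\vt_2]$ the eigenvalue $\fg$ is bounded away from zero, and its spectral projection $\Pi(\zeta)$ is bounded and uniformly continuous. Moreover $e^{-S\fg}e^{S\mathcal A}\to\Pi$ uniformly as $S\to\infty$. Choosing $S$, $\ell$, $T$ in the same order as above, the propagator on each step is $e^{S\fg}(\Pi+\mathcal B)$ with $\norm{\mathcal B}$ as small as we wish, while $\Pi$ varies by $o(1)$. Thus each step preserves the cone $\norm{(1-\Pi)z}\leq\norm{\Pi z}$, and on this cone it multiplies $\norm{\Pi z}$ by at least $\frac12e^{S\fg}\geq e^{S(\fg-\kappa/2)}$.

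Take for $z(\vt_a)$ a unit vector in the range of $\Pi$; it is constant on each beam. The cone estimate and \eqref{eq:zbound} give
\[
\norm{z(\vt_2)}\geq e^{(\fg_*-3\kappa)\Gamma},\qquad\sup_{[\vt_0,\vt_a]}\norm z\leq e^{5\kappa\Gamma}.
\]
Now integrate the equations from $\vt_a$ at fixed $b$, regarding $\psi=\ip{F\alpha}$ as given. Forward in time this gives $\norm{z(\vt_2)}\leq T^C(1+\max|\psi|)$, whence $\max|\psi|\geq e^{(\fg_*-4\kappa)\Gamma}$.

Backward in time it shows that, on each beam, $\alpha(\vt_0)$ and $q(\vt_0)=i\varpi(\vt_0)/\xi$ are superpositions of exponentials $e^{isb}$ with $|s|\leq\int\xi\,d\vt\leq k$, against measures of total variation at most $T^Ce^{5\kappa\Gamma}$. We have
\begin{equation}\label{eq:kj}
k^j\leq(j!)^{\sigma'}\exp(\sigma'k^{1/\sigma'}).
\end{equation}
By \eqref{eq:room}, the $j$-th derivatives of $\alpha(\vt_0)$ and $q(\vt_0)$ are therefore bounded by $e^{6\kappa\Gamma}(j!)^{\sigma'}$. Define
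\[
H_0=e^{-6\kappa\Gamma}\big(F_0\alpha-2(\p_bF_0)q-F_0\p_bq\big)(\vt_0),\qquad\text{so that}\quad F_0H_0=e^{-6\kappa\Gamma}\big(F\alpha-\p_b(Fq)\big)(\vt_0).
\]
For any linear solution with $m=1$, the function $G=\nu-\p_b(Fq)$ satisfies $\ip G=\ip\nu$ and the closed equation
\[
G'+i\xi bG=i\iota\varkappa_1\xi^{-1}\ip G\,\p_bF .
\]
The solutions $Z^{\rm lin}$ and $e^{-6\kappa\Gamma}(F\alpha,\varpi)$ have the same $G$ at time $\vt_0$. Hence $\ip{\nu^{\rm lin}}=e^{-6\kappa\Gamma}\psi$, which proves (b).
\end{proof}

\subsection{Nonlinear analysis: a periodic solution}
\begin{lemma}[Nonlinear growth]\label{lem:periodic}
For large $T$ there exist $0<a\leq e^{-\fg_*\Gamma/3}$ and $t_1\in[cT,2T]$, $t_1\geq t_0$, such that \eqref{eq:fluid} with the datum
\begin{equation}\label{eq:gper}
g^{\rm per}(\tau_0,y,b)=\eps\big(F_0(b)+a\operatorname{Re}(H_0(b)e^{iky})\big)^2
\end{equation}
has a periodic solution on $[t_0,t_1]$, which satisfies
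\[
N^{\rm per}\leq C\eps,\qquad|u|\leq2+\sqrt t,\qquad\norm{E^{\rm per}(t_1)}_{L^\infty}\geq c\sqrt\eps\,T^{-3/2}.
\]
\end{lemma}

\begin{proof}
Let $\bar r=r/2+2\kappa$. Choose $\vt_1\in[\vt_0,\vt_2]$ maximizing $|\ip{\nu^{\rm lin}}(\vt)|\exp(-\int_{\vt_0}^\vt\bar r)$, and put $\mathsf A=|\ip{\nu^{\rm lin}}(\vt_1)|$. By Lemma \ref{lem:growth}(b) the maximum is at least $e^{(\fg_*/2-15\kappa)\Gamma}\geq e^{\fg_*\Gamma/3}$. Thus
\begin{equation}\label{eq:select}
\mathsf A\geq e^{\fg_*\Gamma/3}\exp\int_{\vt_0}^{\vt_1}\bar r,\qquad|\ip{\nu^{\rm lin}}(\vt)|\leq\mathsf A\exp\Big(-\int_\vt^{\vt_1}\bar r\Big)\quad(\vt\leq\vt_1).
\end{equation}
By Lemma \ref{lem:growth}(a), $\mathsf A\leq Ce^{3\vt_1}$. So $\vt_1\geq c\Gamma$, and the corresponding time $t_1$ lies in $[cT,2T]$. Let $a=\delta/\mathsf A$, with $\delta$ a small constant.

For $Z=(\nu,\varpi)$ with $\varpi_0=0$ define
\[
\norm Z_*=\sum_{m\in\mathbb Z}\ \sup_{\vt_0\leq\vt\leq\vt_1}\exp\Big(\int_\vt^{\vt_1}\big(\tfrac r2+2\kappa|m|\big)\Big)\norm{Z_m(\vt)}_{L^\infty_b}.
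\]
The datum \eqref{eq:gper} corresponds to $\varpi=0$ and
\[
\nu=a(F_0H_0e^{i\theta}+\text{c.c.})+a^2\big(\operatorname{Re}(H_0e^{i\theta})\big)^2 .
\]
Integrating the linear equations at fixed $b$ and using \eqref{eq:select}, we get $\norm{aZ^{\rm lin}e^{i\theta}}_*\leq C\delta$. The last term has the harmonics $0,\pm2$, and $a^2\leq\delta^2\exp(-\int_{\vt_0}^{\vt_1}(r+4\kappa))$. By Lemma \ref{lem:growth}(a), its linear evolution has norm at most $C\delta^2$.

Since $|q_m|=|\varpi_m|/(|m|\xi)$, and $|m_1+m_2|\leq2|m_1m_2|$ for nonzero integers, the bilinear form on the right side of \eqref{eq:per} is bounded at time $\vt'$ by
\[
C|m|\sum_{m_1+m_2=m}\norm{Z_{m_1}}_{L^\infty_b}\norm{\tilde Z_{m_2}}_{L^\infty_b}\leq C|m|c_m\exp\Big(-\int_{\vt'}^{\vt_1}(r+2\kappa|m|)\Big),
\]
where $\sum_mc_m\leq\norm Z_*\norm{\tilde Z}_*$. By Lemma \ref{lem:growth}(a), its Duhamel integral at time $\vt$ is at most
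\[
Cc_m\exp\Big(-\int_\vt^{\vt_1}(r+2\kappa|m|)\Big)\int_{\vt_0}^\vt|m|e^{-\kappa|m|(\vt-\vt')}d\vt' ,
\]
and the last integral is at most $1/\kappa$. So the bilinear Duhamel operator is bounded for $\norm\cdot_*$, uniformly in $T$. For small $\delta$, the contraction principle gives a real solution of \eqref{eq:per} with
\[
\norm{Z-a(Z^{\rm lin}e^{i\theta}+\text{c.c.})}_*\leq C\delta^2,\qquad\text{and hence}\qquad|\ip{\nu_1}(\vt_1)|\geq\delta/2 .
\]
This solution is analytic in $\theta$ for $\vt<\vt_1$. It satisfies $N^{\rm per}\leq C\eps$ and $|q|\leq C\delta/\xi\leq\sqrt t$. The first Fourier coefficient of $E^{\rm per}(t_1)$ has modulus $\eps\varkappa_1|\ip{\nu_1}|/k\geq c\sqrt\eps\,T^{-3/2}$.
\end{proof}

\subsection{Localization and loss of decay}
\begin{proof}[Proof of Theorem \ref{thm:instab}(i)]
Let $\chi$ be a Gevrey-$\frac32$ cutoff with values in $[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. At time $\tau_0=1-1/t_0$ we prescribe $g=\mu^2$, where
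\[
\mu(\tau_0,y,w)=\sqrt\eps\,\chi(y)\big(F_0(w)+a\operatorname{Re}(H_0(w)e^{iky})\big).
\]

\medskip\noindent\textbf{The data at time $t=1$.}
We apply Proposition \ref{prop:newton} in case (B), with Gevrey order $\sigma'$, $\lambda_0=1$, and
\[
\eta=\eps^{3/8},\qquad P_j=8C_0\eta\Theta(h_j)+h_j^{-1/(\sigma'-1)} .
\]
For large $T$ we have $P_j\leq2/h_j$. The smallness conditions hold with $C\eps$ in place of $\eps$, because $\Lambda\leq1+\log T$.

To decompose the datum, cut $\chi^2$ at the frequencies $h_j^{-2}$. This gives $\chi^2=\sum_j\chi_j$ with
\[
\norm{\chi_j}_{h_j}\leq C\exp(h_j^{-1}-ch_j^{-4/3})\leq Ce^{-2/h_j}.
\]
Write $g(\tau_0)=\eps\chi^2(F+aG)$, where $G$ is a trigonometric polynomial of degree $2$ in $ky$ with bounded coefficients. Let $j_*$ be the first index with $h_{j_*}k\leq k^{1/\sigma'}$. Then
\[
[G]_{h_{j_*}}\leq C\exp(2k^{1/\sigma'}),\qquad P_{j_*}\leq C\eta\sqrt{t_0}+Ck^{1/\sigma'}=o(\Gamma),
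\]
by \eqref{eq:room} and $\eta\sqrt{t_0}=\eps^{1/8}\Gamma/2$. As $a\leq e^{-\fg_*\Gamma/3}$, it follows that $a[G]_{h_{j_*}}\leq e^{-P_{j_*}}$. Put $g_j=\eps\chi_jF$ for $j<j_*$, and
\[
g_{j_*}=\eps\chi_{j_*}F+\eps aG\sum_{i\leq j_*}\chi_i,\qquad g_j=\eps\chi_j(F+aG)\quad(j>j_*).
\]
Then $\norm{g_j}_{h_j}\leq C\eps e^{-P_j}$ for all $j$. We obtain a solution on $[0,\tau_0]$, and by \eqref{eq:gevrey} its field satisfies
\begin{equation}\label{eq:fieldback}
\int_0^{\tau_0}\norm{\p^m\cE}_{L^\infty}d\tau\leq\Lambda^2\eps\,C^{m+1}(m!)^{\sigma'},\qquad\Lambda^2\eps=o(1).
\end{equation}

Transport $\mu$ by this field, so that $g=\mu^2$ at all times. By \eqref{eq:kj}, \eqref{eq:room} and the bound on $a$,
\[
\norm{\p^\alpha\mu(\tau_0)}_{L^\infty}\leq\sqrt\eps\,C^{|\alpha|+1}(|\alpha|!)^{\sigma'}.
\]
By \eqref{eq:fieldback} and Lemma \ref{lem:gevrey}, the same bound holds at $\tau=0$ with a larger constant. Also $\mu(0)$ is supported in $\{|y|\leq5,\ |w|\leq3\}$. Since $\sigma'<\sigma$, the function $\mu_T(x,v)=\mu(0,x,v-x)$ and its square tend to zero in every $G^\sigma_\lambda$ as $T\to\infty$.

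\medskip\noindent\textbf{The field after time $t_0$.}
Consider the global solution with data $\mu_T^2$. We claim that
\begin{equation}\label{eq:claim}
\norm{E(t)}_{L^\infty}\geq c\sqrt\eps\,t^{-3/2}\qquad\text{for some }t\in[t_0,t_1].
\end{equation}
We may assume that $\norm{E(t)}_{L^\infty}\leq t^{-3/2}$ on $[t_0,t_1]$, that is $|\cE|\leq t^{3/2}$. Then characteristics starting from $|w|\leq2$ at time $t_0$ satisfy $|w|\leq2+2\sqrt t$, and move by at most $6/\sqrt{t_0}$ in $y$. By Lemma \ref{lem:periodic}, the same is true for the periodic solution.

The two solutions agree on $\{|y|\leq1\}$ at time $t_0$. Lemma \ref{lem:compare} with $\varsigma=\sqrt{t_0}=\eps^{-1/4}\Gamma/2$ and $\bar N=C\eps$ gives
\[
|E-E^{\rm per}|(t_1,t_1y)\leq C\exp\big(C\Gamma-\tfrac12\eps^{-1/4}\Gamma\big)\leq T^{-2},\qquad|y|\leq2\pi/k .
\]
Since this range contains a full period, Lemma \ref{lem:periodic} gives \eqref{eq:claim} with $t=t_1$. Finally $\sqrt\eps\geq c(\log t)^{-5}$ for $t\geq t_0$, and it suffices to let $T\to\infty$ along a sequence.
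\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:instab}(ii)]
For $M\in\mathbb N$ let $\mathcal C_M$ be the set of data in the complete metric space $\mathcal D^\sigma_\lambda$ such that
\[
\norm{E(t)}_{L^\infty}\leq Mt^{-3/2}(\log t)^{-6}\qquad\text{for all }t\geq2 .
\]
By Baire's theorem it suffices to show that each $\mathcal C_M$ is closed and has empty interior. On a bounded time interval the displacement of the characteristics is bounded in terms of the mass. So Lemma \ref{lem:compare} applies with $\tau_0=0$ and a small $\varsigma>0$, uniformly for data of bounded mass. In particular $E(t,x)$ depends continuously on $f_0$ in the $L^1$ norm, and $\mathcal C_M$ is closed.

Let $f_0\in\mathcal D^\sigma_\lambda$ have compact support. For large $j$ the datum
\[
f_0(x,v)+\mu_j^2(x-y_*,v-y_*)\in\mathcal D^\sigma_\lambda
\]
is as close to $f_0$ as we wish, uniformly in $y_*\in\R$, and $\norm{E_j(t_j)}_{L^\infty}>Mt_j^{-3/2}(\log t_j)^{-6}$. Fix such a $j$. Equation \eqref{eq:g} is invariant under translations in $y$. After translating by $y_*$, Lemma \ref{lem:compare} shows that the field of this datum at time $t_j$ converges pointwise to $E_j(t_j)$ as $y_*\to\infty$. Hence the datum is not in $\mathcal C_M$ for large $y_*$. Since compactly supported data are dense, $\mathcal C_M$ has empty interior.
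\end{proof}

\appendix
\section{Proofs of auxiliary statements}

The first lemma is a weighted form of Hauray's one-dimensional weak-strong estimate \cite{Hau}. The square root in the exponent comes from the second order structure of the characteristics, as in \cite{Iac}.

\begin{lemma}\label{lem:compare}
Let $g_1,g_2\geq0$ be solutions of \eqref{eq:g} on $[\tau_0,\tau_1]$ with Lipschitz fields and with bounded data supported in $\{|w|\leq R\}$, and let $N_2\leq\bar N$. Suppose that for both solutions the characteristics starting from any $(y_0,w_0)$ with $|w_0|\leq R$ stay within distance $d$ of $y_0$. If $0<\varsigma\leq\min\{t_0/2,6/d\}$, then with an absolute constant $C$
\[
|E_1-E_2|(t,ty)\leq Ce^{C\sqrt{\bar Nt}+\varsigma|y|}\,\mathcal I,\qquad\mathcal I=\iint e^{-\varsigma|y_0|}|g_1-g_2|(\tau_0)\,dy_0\,dw_0 .
\]
\end{lemma}

\begin{proof}
Let $Y_i(\tau,z)$ be the position of the characteristic starting from $z=(y_0,w_0)$. Put $\Delta=|Y_1-Y_2|$ and $D(\tau)=\sup_ze^{-\varsigma|y_0|}\Delta$. With $\mathsf k(y)=\frac12\operatorname{sgn}(y)e^{-t|y|}$ we have
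\[
E_i(t,ty)=\iota\int\mathsf k(y-Y_i)\,g_i(\tau_0,z)\,dz,\qquad\int e^{\varsigma|\zeta|}\,|d\mathsf k|(\zeta)\leq3 .
\]
Replacing $g_1$ by $g_2$ in the formula for $E_1$ costs at most $Ce^{\varsigma|y|}\mathcal I$. Next,
\[
\int|\mathsf k(y-Y_1)-\mathsf k(y-Y_2)|\,g_2(\tau_0,z)\,dz\leq\iint\mathbf 1_{\{|y-\zeta-Y_2|\leq\Delta\}}\,g_2(\tau_0,z)\,dz\,|d\mathsf k|(\zeta).
\]
On the set in the indicator we have $|y_0|\leq|y|+|\zeta|+3d$, so that $\Delta\leq CDe^{\varsigma|y|+\varsigma|\zeta|}$. Since $N_2\leq\bar N$, the inner integral is at most $C\bar NDe^{\varsigma|y|+\varsigma|\zeta|}$. Thus
\[
|E_1-E_2|(t,ty)\leq Ce^{\varsigma|y|}V,\qquad V=\mathcal I+\bar ND .
\]
Now $\p_\tau^2Y_i=\cE_i(Y_i)$ and $|\p\cE_2|\leq t^3\bar N$, so
\[
V(\tau)\leq\mathcal I+C\bar N\int_{\tau_0}^\tau\int_{\tau_0}^{\tau'}t^3V\,d\tau''\,d\tau' .
\]
Because $t^3$ is increasing, this implies $V\leq\mathcal I\exp\int\sqrt{C\bar Nt^3}\,d\tau\leq\mathcal Ie^{C\sqrt{\bar Nt}}$.
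\end{proof}

\begin{lemma}\label{lem:gevrey}
Let $\mu$ solve $\p_\tau\mu+w\p\mu+\cE(\tau,y)\p_w\mu=0$ on an interval of length at most $1$. Let $\sigma\geq1$, and suppose that for some $\vr_0>0$
\[
\int e(\tau)\,d\tau\leq1,\qquad e(\tau):=\sum_{l\geq1}\frac{\vr_0^{l-1}}{(l!)^\sigma}\norm{\p^l\cE(\tau)}_{L^\infty}.
\]
Let $S_m=\max_{|\alpha|=m}\norm{\p^\alpha\mu}_{L^\infty}$ and $\mathcal G_\vr=\sum_m\vr^m(m!)^{-\sigma}S_m$. Then $\mathcal G_{\vr_0/9}(\tau)\leq\mathcal G_{\vr_0}(\tau')$ for all $\tau,\tau'$.
\end{lemma}

\begin{proof}
Differentiating the equation gives, in either direction of time,
\[
S_m'\leq mS_m+\sum_{l=1}^m\binom ml\norm{\p^l\cE}_{L^\infty}S_{m-l+1}.
\]
Since $\binom ml\geq m-l+1$ for $1\leq l\leq m$, we have
\[
\binom ml\frac1{(m!)^\sigma}\leq\frac{m-l+1}{(l!)^\sigma((m-l+1)!)^\sigma}.
\]
Hence for $\vr(\tau)\leq\vr_0$
\[
\mathcal G_\vr'\leq\Big(\frac{\vr'}\vr+1+e\Big)\sum_mm\frac{\vr^m}{(m!)^\sigma}S_m ,
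\]
and likewise for the partial sums. It remains to take $\vr'=-(1+e)\vr$.
\end{proof}

\end{document}
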